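\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\FF}{\mathbb F}\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\Zhat}{\widehat{\mathbb Z}}
\newcommand{\OO}{\mathcal O}\newcommand{\calF}{\mathcal F}\newcommand{\calT}{\mathcal T}
\newcommand{\X}{\mathscr X}\newcommand{\EE}{\mathbf E}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Aut}{Aut}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}
\title{The Lang--Trotter Conjectures on Average in One-Parameter Families}
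\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming a weak form of the Riemann hypothesis for Hasse--Weil zeta functions, we prove that the Lang--Trotter conjecture holds on average, for each fixed trace, in every non-isotrivial one-parameter family of elliptic curves over $\QQ$. We prove a similar statement for Frobenius fields. Both follow from an equidistribution theorem inside single isogeny classes. Its proof rests on the independence of the Hecke translates of a noncongruence cover.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Overview}
Lang and Trotter \cite{LT} conjectured that a non-CM elliptic curve over $\QQ$ has a given trace of Frobenius at about $\sqrt x/\log x$ of the primes up to $x$. Sieving with the Galois representations on torsion points does not come close to this. Under the Generalized Riemann Hypothesis it gives an upper bound of about $x^{4/5}$ \cite{MMS}, \cite[\S7]{Zyw}.

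The main evidence for the conjecture is that it holds on average over all curves, and over certain families parametrized by modular curves. There Deuring's theorem converts the problem into one about class numbers. For a general one-parameter family there is no class number formula. One has to count points in a subset of $\FF_p$ of size about $\sqrt p$, while the error terms in the Chebotarev and Sato--Tate theorems over $\FF_p$ only isolate subsets of size about $p^{3/4}$.

In this paper we treat an arbitrary family. We do not try to detect the trace by congruences. We use only that it is an isogeny invariant, and we sieve with a second system of independent Galois representations, obtained by translating the family by isogenies. The general result is Theorem~\ref{T:main}; its applications are given in \S\ref{SS:trace} and \S\ref{SS:field}.

Our results concern averages and say nothing about an individual curve. The applications are also conditional, on the following hypothesis for some $1/2\le\theta<1$.

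\begin{hyp}[$\mathrm{RH}(\theta)$]\hfill
\begin{enumerate}
\item No Dedekind zeta function has a zero with real part greater than $\theta$.
\item For each abelian variety $J/\QQ$, the completed $L$-function of $J$ is entire of finite order, satisfies the usual functional equation under $s\mapsto 2-s$, and has no zero with real part greater than $\theta+1/2$.
\end{enumerate}
\end{hyp}

The case $\theta=1/2$ is the usual Riemann hypothesis for these functions, but any $\theta<1$ will do. Part (i) has recently been announced for a suitable $\theta<1$ \cite{OAI,CT}; we do not use this. Part (ii) is open. Without the hypothesis our method misses a fixed trace by a factor $x^{\varepsilon}$.

\subsection{Application: Primes with a given trace}\label{SS:trace}
Take $f,g\in\ZZ[T]$ such that
\[
E\colon\; y^2=x^3+f(T)x+g(T)
\]
has nonzero discriminant $\Delta(T)$ and nonconstant $j$-invariant. Let $H\subseteq\GL_2(\Zhat)$ be the image of the Galois representation on the torsion of $E/\QQ(T)$, and let $H_m$ be its reduction modulo $m$. For an integer $t$, the Lang--Trotter constant attached to $H$ is
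\[
C_t=\frac2\pi\,\lim_m\frac{m\,|\{h\in H_m:\tr h=t\}|}{|H_m|},
\]
with $m$ ordered by divisibility. For $u\in\ZZ$ write $E_u$ for the fibre at $T=u$, and put
\[
\Pi_{u,t}(x)=|\{p\le x:\ p\nmid\Delta(u),\ a_p(E_u)=t\}|.
\]

\begin{thm}\label{T:trace}
Assume $\mathrm{RH}(\theta)$ for some $\theta<1$. Fix $E$ as above and an integer $t$, and let $X=X(x)$.
\begin{enumerate}
\item If $X/x\to\infty$, then
\[
\frac1X\sum_{1\le u\le X}\Pi_{u,t}(x)=(C_t+o(1))\frac{\sqrt x}{\log x}.
\]
\item If $X/x^2\to\infty$, then $\Pi_{u,t}(x)=(C_t+o(1))\sqrt x/\log x$ for all but $o(X)$ of the integers $1\le u\le X$.
\end{enumerate}
\end{thm}

\begin{remark}
The group $H$ is open and the trace is a submersion on it. So $C_t>0$ exactly when $H$ contains an element of trace $t$. This always holds for $t=0$, because of complex conjugation. If $H=\GL_2(\Zhat)$, then $C_0=\pi/3$, the constant of Fouvry and Murty \cite{FM}.
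\end{remark}

\subsection{Application: Primes with a given Frobenius field}\label{SS:field}
For an imaginary quadratic field $K$, let $\Pi_{u,K}(x)$ be the number of $p\le x$ such that $p\nmid\Delta(u)$ and $\QQ(\sqrt{a_p(E_u)^2-4p})=K$.

\begin{thm}\label{T:field}
Assume $\mathrm{RH}(\theta)$ for some $\theta<1$, and fix $E$. For all but finitely many $K$ there is a constant $C_K\geq 0$ such that both parts of Theorem~\ref{T:trace} hold with $\Pi_{u,K}$ and $C_K$ in place of $\Pi_{u,t}$ and $C_t$.
\end{thm}

The excluded fields are those inside $\QQ(\zeta_N)$, for the level $N$ chosen in \S\ref{SS:setup}.

\subsection{Earlier work}
The average over all Weierstrass equations was found by Fouvry and Murty \cite{FM} for $t=0$ and by David and Pappalardi \cite{DP} for general $t$; see also \cite{Baier,Jones}. Families with prescribed torsion are treated in \cite{James,BBIJ}, and further special families in \cite{FW,AH}. For arbitrary one-parameter families, upper bounds were given by Cojocaru and Hall \cite{CH}, Cojocaru and Shparlinski \cite{CS}, and Sha and Shparlinski \cite{SS}. We know of no earlier asymptotic formula, conditional or not, for a fixed trace in a general family. Katz \cite{Katz} posed the corresponding problem for a family over a finite field, and studied it for modular curves.

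Several of our tools are borrowed. Averaging a short sum over shifts that preserve its range is a classical device of Vinogradov and Burgess; compare \cite{FKM}. In \S\ref{S:indep} we combine an amalgam with the congruence subgroup property. This is the argument used by Serre, Thompson and Berger for Hecke operators on noncongruence subgroups \cite{Thompson,Berger}, and by Ribet for Ihara's lemma \cite{Ribet}. The evaluation of the main term follows \cite{DP} and Gekeler \cite{Gekeler}.

\subsection{An explanatory example}
Suppose that $j(E)=T^2+1$ and $t=0$. Let $S_p$ be the set of supersingular $j$-invariants in $\FF_p$; it has about $\sqrt p$ elements. With $\chi$ the quadratic character, the number of supersingular fibres is essentially
\[
|S_p|+\sum_{j\in S_p}\chi(j-1).
\]
We need cancellation in the sum.

Choose $r$ small primes that split in $\QQ(\sqrt{-p})$, and let $R$ be their product. Each point of $S_p$ lifts to $X_0(R)(\FF_p)$. A lift determines $2^r$ isogenous points $j_d\in S_p$, one for each $d\mid R$. If $\chi(j-1)$ is biased on $S_p$, then for a good proportion of these lifts the $2^r$ signs $\chi(j_d-1)$ are biased too.

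On the whole of $X_0(R)$, however, these signs are independent. If $2^r$ is a large power of $\log p$, a bias has probability less than $p^{-2}$. The number of conditions is exponential in $r$, so we can reach this with $R=p^{o(1)}$. Weil's theorem then bounds the number of biased points by $p^{1/2+o(1)}$, which just fails to give a contradiction. But the error term is a combination of Frobenius traces of curves over $\QQ$ that do not depend on $p$. Under $\mathrm{RH}(\theta)$, summing over $p$ saves a power of $p$.

\subsection{Notation}
The letters $p$, $q$ and $\ell$ denote primes. For a negative discriminant $D$, we write $\chi_D$ for the Kronecker symbol, and $h(D)$ and $w(D)$ for the class number and the number of units of the order of discriminant $D$. A sum $\sum'$ over the $\FF_p$-points of a stack runs over isomorphism classes $z$, each weighted by $1/|\Aut z|$. Implied constants may depend on the family and on any quantity that is called fixed.

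\section{Equidistribution in isogeny classes}
\subsection{Setup and statement}\label{SS:setup}
Fix a smooth geometrically connected curve $U/\QQ$ and an elliptic curve $E\to U$ with nonconstant $j$-invariant. Let $H\subseteq\GL_2(\Zhat)$ be the arithmetic monodromy group of its torsion, and $H^g\subseteq\SL_2(\Zhat)$ the geometric one. Both are open. Choose a multiple $N$ of $6$ such that each of them contains the principal congruence subgroup of level $N$ of its ambient group. Let $G$ and $G^g$ be their reductions modulo $N$.

Let $k$ be the field of constants of $\QQ(U)(E[N])$. It contains a primitive $N$th root of unity $\zeta$, and $\Gal(k/\QQ)=G/G^g$. Let $Y(N)_k$ classify elliptic curves over $k$-schemes together with a basis of the $N$-torsion of Weil pairing $\zeta$. The group $G$ acts on bases and on $k$, and we form the quotient stack
\[
\X=[Y(N)_k/G].
\]
It is geometrically connected over $\QQ$, and finite \'etale over the moduli stack of elliptic curves. The family $E$ defines a map $U\to\X$. One should think of $\X$ as the largest modular curve through which the family factors.

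After removing finitely many points from $U$, we can choose a multiple $N_0$ of $N$, a polynomial $P\in\ZZ[j]$ divisible by $j(j-1728)$, and models over $\ZZ[1/N_0]$ with the following properties. The field $k$ is unramified away from $N_0$, the leading coefficient of $P$ is a unit in $\ZZ[1/N_0]$, and $U$ is finite \'etale over the open substack $P(j)\neq0$ of $\X$. Let $n$ be the degree of this cover.

For $p\nmid N_0$ and $z\in\X(\FF_p)$, let $a(z)$ be the trace of Frobenius of the underlying elliptic curve. For $t^2<4p$ define
\[
A(p,t)=|\{u\in U(\FF_p):a(E_u)=t\}|\quad\text{and}\quad M(p,t)=\sideset{}{'}\sum_{z\in\X(\FF_p),\ a(z)=t}1.
\]
The first number is the one we want. The second is a sum of class numbers, and Deuring's theorem gives $M(p,t)\ll\sqrt p\,(\log p)^2$.

\begin{thm}\label{T:main}
Fix $B,\varepsilon>0$. Let $\calT$ be any set of pairs $(p,t)$ with $p\le x$, $p\nmid N_0$ and $t^2<4p$. Assuming $\mathrm{RH}(\theta)$, we have
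\[
\sum_{(p,t)\in\calT}|A(p,t)-M(p,t)|\ll\frac1{(\log x)^B}\sum_{(p,t)\in\calT}M(p,t)+x^{\theta+1/2+\varepsilon}.
\]
Unconditionally, the same bound holds with $\theta=1$. The implied constant does not depend on $\calT$.
\end{thm}

For a fixed trace, $\sum M(p,t)$ has size $x^{3/2}/\log x$. This is why we need some $\theta<1$.

\subsection{Averaging over isogenies}
For $z\in\X(\FF_p)$, let $\phi(z)$ be the number of $\FF_p$-points in the fibre of $U\to\X$ over $z$. Then $0\le\phi\le n$ and
\[
A(p,t)=\sideset{}{'}\sum_{a(z)=t}\phi(z).
\]
In particular $A(p,t)\le nM(p,t)$.

Let $R$ be a product of $r$ distinct primes $\ell\equiv1\pmod N$. Let $\X_R$ classify points of $\X$ together with a cyclic subgroup of order $R$. An isogeny of degree $d\equiv1\pmod N$ carries a basis of the $N$-torsion to a basis with the same Weil pairing. So for $d\mid R$, dividing by the subgroup of order $d$ defines a map $\pi_d\colon\X_R\to\X$. We have $\pi_d=\pi_1\circ w_d$, where $w_d$ is the Atkin--Lehner involution. For $p\nmid N_0R$ and $z\in\X_R(\FF_p)$, put
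\[
\Phi_R(z)=2^{-r}\sum_{d\mid R}\big(\phi(\pi_dz)-1\big).
\]

\begin{lemma}\label{L:cube}
Suppose that $p\nmid N_0R$, that $M(p,t)>0$, and that $\chi_{t^2-4p}(\ell)=1$ for every $\ell\mid R$. Then for each integer $s\ge1$,
\[
M(p,t)\Big|\frac{A(p,t)}{M(p,t)}-1\Big|^{2s}\le\sideset{}{'}\sum_{z\in\X_R(\FF_p),\ a(z)=t}\Phi_R(z)^{2s}.
\]
\end{lemma}
\begin{proof}
On a curve of trace $t$, Frobenius has two distinct eigenvalues in $\FF_\ell$ for each $\ell\mid R$. Such a curve therefore has exactly $2^r$ rational cyclic subgroups of order $R$. So the points $z$ in the sum have total weight $2^rM(p,t)$, and the sum of $\phi(\pi_1z)$ over them is $2^rA(p,t)$. Each $w_d$ permutes these points, so the same is true of $\phi(\pi_dz)$. The mean value of $\Phi_R$ on them is thus $A(p,t)/M(p,t)-1$. Now apply H\"older's inequality.
\end{proof}

The right-hand side is a sum of nonnegative terms, so we may drop the condition $a(z)=t$. What remains is a complete sum over a modular curve.

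\section{Independence of Hecke translates}\label{S:indep}
In this section we work over $\CC$. Let $\calF_m$ be the field of modular functions for $\Gamma(m)$, and put $\calF=\bigcup_m\calF_m$. The substitution $\tau\mapsto d\tau$ is an automorphism of $\calF$. For a finite extension $L/\calF$, let $L^{(d)}$ be its translate under this automorphism.

Pull the cover $U\to\X$ back to $\Spec\calF$. Since $H^g$ contains the whole principal congruence subgroup of level $N$, the pullback to $Y(m)$ is connected for every multiple $m$ of $N$. We thus obtain a field extension $L/\calF$ of degree $n$. Let $\widetilde L$ be its Galois closure, and let $\Omega\subseteq\mathfrak S_n$ be the Galois group of $\widetilde L/\calF$.

\begin{prop}\label{P:indep}
There is an integer $N_1\geq 1$ such that, for every squarefree $R$ prime to $N_1$, the fields $\widetilde L^{(d)}$ with $d\mid R$ are linearly disjoint over $\calF$.
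\end{prop}

\subsection{A group theoretic lemma}
For $\ell\nmid m$ and $m\geq3$, put $g=\operatorname{diag}(\ell,1)$ and
\[
\Gamma=\Gamma(m),\qquad\Gamma'=g^{-1}\Gamma g,\qquad\Gamma\cap\Gamma'=\Gamma(m)\cap\Gamma_0(\ell).
\]
Let $\Lambda$ be the principal congruence subgroup of level $m$ in $\SL_2(\ZZ[1/\ell])$. We use two facts. First, $\Lambda$ is the amalgam of $\Gamma$ and $\Gamma'$ over $\Gamma\cap\Gamma'$ \cite[II.1.4]{Trees}. Second, every subgroup of finite index in $\Lambda$ contains a principal congruence subgroup of $\SL_2(\ZZ[1/\ell])$ \cite{SerreCSP}.

\begin{lemma}\label{L:group}
Let $S$ be a finite simple group, possibly cyclic, of order prime to $\ell$. There are no homomorphisms $\rho\colon\Gamma\to S$ and $\rho'\colon\Gamma'\to S$ that agree on some congruence subgroup and are surjective on every congruence subgroup.
\end{lemma}
\begin{proof}
Suppose that they exist and agree on $\Gamma(m')$. After replacing $m$ by a multiple prime to $\ell$, we may assume that $m'=m\ell^e$ with $e\geq1$. For $\gamma\in\Gamma\cap\Gamma'$, put $\psi(\gamma)=\rho(\gamma)^{-1}\rho'(\gamma)$. The group $\Gamma(m')$ is normalized by $\gamma$ and maps onto $S$, so $\psi(\gamma)$ is central. Hence $\psi$ is a homomorphism from $(\Gamma\cap\Gamma')/\Gamma(m')$ to the centre of $S$.

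We claim that $\psi$ is trivial. This is clear unless $S$ is cyclic, of prime order $q\ne\ell$. In that case $\psi$ factors through the map $\Gamma\cap\Gamma'\to\FF_\ell^\times$ given by a diagonal entry. Let $Y=(\Gamma\cap\Gamma')\backslash\HH$. It classifies curves with a level $m$ structure and a subgroup $C$ of order $\ell$. The $S$-torsor over $Y$ defined by $\psi$ has two descriptions. We compare them over a large finite extension $W$ of the Witt vectors of $\overline\FF_\ell$.

On the one hand, $\rho$ and $\rho'$ define $S$-torsors over $Y(m)$. Since $q\neq\ell$, these extend to \'etale torsors over $Y(m)_W$ \cite[XIII]{SGA1}. Pulling back along the two degeneracy maps, we see that $\psi$ extends to an \'etale torsor over the whole moduli scheme $Y_W$, including its supersingular points.

On the other hand, let $Y'\subseteq Y_W$ be the open subscheme on which $C$ is \'etale. It is smooth over $W$. On $Y'$ the torsor $\psi$ is induced from the $\FF_\ell^\times$-torsor of generators of $C$. The special fibre of the latter is the Igusa cover, which is totally ramified at the supersingular points \cite[Theorem~12.6.1]{KM}.

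Since $Y'$ is normal, two \'etale torsors over it with the same generic fibre are isomorphic. So the degree $q$ quotient of the Igusa cover would be unramified at the supersingular points if $\psi$ were nontrivial. This proves the claim.

It follows that $\rho$ and $\rho'$ glue to a homomorphism $\Lambda\to S$. Its kernel contains a principal congruence subgroup. So $\rho$ is trivial on a congruence subgroup of $\Gamma$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{P:indep}}
Choose a multiple $N_1$ of $N\cdot n!$ such that $\widetilde L=L_0\calF$ for some Galois extension $L_0/\calF_{N_1}$ with group $\Omega$. We use induction on the number of prime factors of $R$.

Write $R=R'\ell$ and $m=N_1R'$. For $d\mid R'$, the translate of $\calF_{N_1}$ by $\tau\mapsto d\tau$ lies in $\calF_m$. Let $A_0$ be the compositum of $\calF_m$ and the translates of $L_0$ by the $d\mid R'$. By the inductive hypothesis, $A_0/\calF_m$ is Galois with group $\prod_{d\mid R'}\Omega$ and is linearly disjoint from $\calF$. Put $A=A_0\calF$. We must show that $A\cap A^{(\ell)}=\calF$.

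Suppose not. Then $A\cap A^{(\ell)}$ contains a Galois extension $C/\calF$ with simple group $S$. The order of $S$ is prime to $\ell$ because $\ell>n$. Since $C\subseteq A$, the extension $C$ descends to an $S$-cover of $\Gamma\backslash\HH$. Since $C\subseteq A^{(\ell)}$, it also descends to an $S$-cover of $\Gamma'\backslash\HH$.

These two covers become isomorphic at some finite level. They therefore have the same set of branch points in $\HH$. This set is closed and discrete, and it is invariant under $\Gamma$ and $\Gamma'$, hence under $\Lambda$. As $\Lambda$ contains the translations by $m/\ell^e$ for all $e$, the set is empty.

The two covers are thus given by homomorphisms $\rho\colon\Gamma\to S$ and $\rho'\colon\Gamma'\to S$. With a suitable choice of base points they agree on a congruence subgroup. They are surjective on every congruence subgroup because $C$ is a field. This contradicts Lemma~\ref{L:group}. \qed

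\section{Proof of Theorem~\ref{T:main}}
Call $R$ \emph{admissible} if it is a product of distinct primes $\ell\equiv1\pmod N$ that do not divide $N_0N_1$. Throughout this section we either assume $\mathrm{RH}(\theta)$ or take $\theta=1$.

\subsection{A moment estimate}
\begin{prop}\label{P:moment}
There is an absolute constant $c$ such that, for all $x\geq2$, all $s\ge1$, and all admissible $R$ with $r$ prime factors,
\[
\sum_{\substack{p\le x\\ p\nmid N_0R}}\ \sideset{}{'}\sum_{z\in\X_R(\FF_p)}\Phi_R(z)^{2s}\ll x^2\Big(\frac{(n+1)^2s^2}{2^r}\Big)^s+\big((2n)^sR\big)^c\,x^{\theta+1/2}(\log x)^2.
\]
\end{prop}
\begin{proof}
Let $\Psi_d(j,j')$ be the modular polynomial of level $d$. Let $P_R\in\ZZ[j]$ be the primitive squarefree part of
\[
\prod_{d\mid R}\operatorname{Res}_{j'}\big(\Psi_d(j,j'),P(j')\big).
\]
Its leading coefficient is a unit in $\ZZ[1/N_0]$. The degree and logarithmic height of $\Psi_d$ are bounded by a polynomial in $d$ \cite{Cohen}. So $\deg P_R$ and $\log|\operatorname{disc}P_R|$ are $\ll R^{O(1)}$.

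Let $\X_R^\circ\subseteq\X_R$ be the locus where $P_R(j)\ne0$. Each $\pi_d$ maps it into the locus where $P(j)\neq0$. The points of $\X_R(\FF_p)$ above a given $j$ have total weight $\ll R^2$, and $|\Phi_R|\le n$. We may therefore replace $\X_R$ by $\X_R^\circ$ at an acceptable cost.

For a tuple $\mathbf d=(d_1,\dots,d_{2s})$ of divisors of $R$ and a subset $I\subseteq\{1,\dots,2s\}$, let $Y_{\mathbf d,I}$ be the fibre product over $\X_R^\circ$ of the covers $\pi_{d_i}^*U$ with $i\in I$. If $I\neq\emptyset$ this is a scheme. If $I=\emptyset$ we take the coarse space of $\X^\circ_R$, which has the same weighted number of $\FF_p$-points. Expanding the power gives
\begin{equation}\label{E:expand}
\sideset{}{'}\sum_{z\in\X^\circ_R(\FF_p)}\Phi_R(z)^{2s}=2^{-2rs}\sum_{\mathbf d}\sum_I(-1)^{|I|}\,|Y_{\mathbf d,I}(\FF_p)|.
\end{equation}
Each $Y_{\mathbf d,I}$ is finite \'etale over $\Spec\ZZ[1/N_0R][j,1/P_R]$. Its degree is at most some $m\ll n^{2s}R^2$ that does not depend on $\mathbf d$ or $I$.

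Put $Q=N_0R\,m!\,|\operatorname{disc}P_R|$, so that $\log Q\ll(n^sR)^{O(1)}$. The primes dividing $Q$ contribute $\ll(n^sR)^{O(1)}x$ by the trivial bound. For $p\nmid Q$, let $c_{\mathbf d,I}(p)$ be the number of geometric components of $Y_{\mathbf d,I}$ fixed by Frobenius at $p$. By Lemma~\ref{L:points}, after summing over $p$ we may replace $|Y_{\mathbf d,I}(\FF_p)|$ in \eqref{E:expand} by $c_{\mathbf d,I}(p)\,p$. The total error is absorbed by the second term of the proposition.

It remains to study $\sum_I(-1)^{|I|}c_{\mathbf d,I}(p)$. Over $\CC$, the stack $\X_R$ is connected. It is uniformized by $\tau\mapsto\CC/(\ZZ\tau+\ZZ)$, with the basis $(\tau/N,1/N)$ and the subgroup generated by $1/R$. Since $d\equiv1\pmod N$, the map $\pi_d$ is induced by $\tau\mapsto d\tau$. So $\pi_d^*U$ pulls back to the extension $L^{(d)}$ of $\calF$.

By Proposition~\ref{P:indep}, for each $d\mid R$ the geometric fundamental group of $\X_R^\circ$ has a subgroup that acts transitively on the fibre of $\pi_d^*U$, and trivially on the fibre of $\pi_{d'}^*U$ for all $d'\neq d$. Suppose that the entry $d_i$ occurs only once in $\mathbf d$, and that $i\notin I$. Then $Y_{\mathbf d,I\cup\{i\}}\to Y_{\mathbf d,I}$ induces a Galois equivariant bijection on geometric components. The terms for $I$ and $I\cup\{i\}$ cancel, and the alternating sum is $0$.

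The remaining tuples have at most $s$ distinct entries, so there are at most $2^{rs}s^{2s}$ of them. For each one, $c_{\mathbf d,I}(p)\le n^{|I|}$, and the alternating sum is at most $(n+1)^{2s}$ in absolute value. Summing over $p\le x$ gives the first term of the proposition.
\end{proof}

\subsection{Completion of the proof}
Fix $0<\delta\le1/4$ with $2B\delta\le\varepsilon/2$. Put
\[
s=\Big\lceil\frac{\delta\log x}{\log\log x}\Big\rceil,
\]
and let $r$ be the least integer with $2^r\ge(\log x)^{2/\delta}$. Then
\[
2^{rs}\ge x^2,\qquad s^{2s}\le x^{2\delta+o(1)},\qquad(2n)^s=x^{o(1)},\qquad(\log x)^{2sB}\le x^{\varepsilon/2+o(1)}.
\]

Call $(p,t)$ \emph{bad} if $|A(p,t)-M(p,t)|>(\log x)^{-B}M(p,t)$. Since $A(p,t)\le nM(p,t)$, it suffices to show that the sum of $M(p,t)$ over the bad pairs is $\ll x^{\theta+1/2+\varepsilon}$.

Let $y=(\log x)^{\kappa}$, with $\kappa$ as in Lemma~\ref{L:split}. Under $\mathrm{RH}(\theta)$, that lemma gives for every pair $(p,t)$ an admissible $R$, prime to $p$, that is a product of $r$ primes $\ell\le y$ with $\chi_{t^2-4p}(\ell)=1$. Unconditionally it does so unless $\QQ(\sqrt{t^2-4p})$ is one of $O(x^{\varepsilon/2})$ fields. Each such field accounts for $O(x)$ pairs. These pairs contribute $\ll x^{3/2+\varepsilon}$, which is acceptable when $\theta=1$.

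We have $R\le y^r=\exp(O((\log\log x)^2))=x^{o(1)}$. In particular only $x^{o(1)}$ values of $R$ occur. By Lemma~\ref{L:cube} and Proposition~\ref{P:moment}, the bad pairs with a given $R$ satisfy
\[
\sum M(p,t)\le(\log x)^{2sB}\sum_{\substack{p\le x\\ p\nmid N_0R}}\ \sideset{}{'}\sum_{z\in\X_R(\FF_p)}\Phi_R(z)^{2s}\le x^{\varepsilon/2+o(1)}\big(x^{2\delta}+x^{\theta+1/2}\big).
\]
Summing over $R$ proves the theorem. \qed

\section{The Lang--Trotter conjectures}
In this section we assume $\mathrm{RH}(\theta)$ with $\theta<1$. We evaluate $M(p,t)$ on average and deduce Theorems~\ref{T:trace} and~\ref{T:field}.

\subsection{A class number formula}
For $p\nmid N_0$, let $c_p\in G/G^g=\Gal(k/\QQ)$ be a Frobenius element at $p$, viewed as a subset of $G$. For $\sigma\in\GL_2(\ZZ/N\ZZ)$ and $c\in G/G^g$, put
\[
\nu(\sigma,c)=\frac{|\{\gamma\in\GL_2(\ZZ/N\ZZ):\gamma^{-1}\sigma\gamma\in c\}|}{\varphi(N)\,|G^g|}.
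\]
This depends only on the conjugacy classes of $\sigma$ and $c$.

Let $D=t^2-4p$. If $D/b^2$ is a discriminant, let $\OO$ be the order of that discriminant, and let $\sigma_b$ be the matrix of multiplication by $(t+\sqrt D)/2$ on $\OO/N\OO$. Summing over such $b\geq1$, define
\[
F(p,t)=\sum_b\frac{\nu(\sigma_b,c_p)}{b}\,L(1,\chi_{D/b^2}).
\]

\begin{lemma}\label{L:mass}
If $\QQ(\sqrt D)\not\subseteq\QQ(\zeta_N)$, then $M(p,t)=\dfrac{\sqrt{|D|}}{2\pi}F(p,t)$.
\end{lemma}
\begin{proof}
There are $h(D/b^2)$ curves over $\FF_p$ with trace $t$ whose ring of $\FF_p$-endomorphisms is $\OO$. Each has $w(D/b^2)$ automorphisms, and the invertible ideals of $\OO$ permute these curves by isogenies \cite{Waterhouse,Schoof}. On the $N$-torsion of each of them, Frobenius is conjugate to $\sigma_b$ \cite{Lenstra}.

For such a curve $E'$ and a primitive $N$th root of unity $\xi$, let $n_{E'}(\xi)$ be the number of bases of $E'[N]$ of Weil pairing $\xi$ in which the matrix of Frobenius lies in $c_p$. The fibre of $\X$ over $E'$ has $n_{E'}(\bar\zeta)/|G^g|$ rational points. Here $\bar\zeta$ is the reduction of $\zeta$ at the prime of $k$ used to define $c_p$.

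An isogeny $E'\to E''$ of degree $a$ prime to $N$ gives $n_{E''}(\xi^a)=n_{E'}(\xi)$. By our assumption on $D$, every class in $(\ZZ/N\ZZ)^\times$ contains the norm of an invertible ideal of $\OO$. So $\sum_{E'}n_{E'}(\xi)$ does not depend on $\xi$. Averaging over $\xi$ gives
\[
M(p,t)=\sum_b\frac{h(D/b^2)}{w(D/b^2)}\,\nu(\sigma_b,c_p).
\]
The lemma now follows from Dirichlet's class number formula.
\end{proof}

\subsection{Asymptotics for a fixed trace}
\begin{lemma}\label{L:avg}
For fixed $t$, we have $\sum_{p\le x}F(p,t)=\big(\frac\pi2C_t+o(1)\big)x/\log x$.
\end{lemma}
\begin{proof}
Write $F(p,t)=\sum_{b,m}F_{b,m}/(bm)$, where $F_{b,m}=\nu(\sigma_b,c_p)\chi_{D/b^2}(m)$ if $D/b^2$ is a discriminant and $F_{b,m}=0$ otherwise. The function $F_{b,m}$ is bounded, and depends only on $c_p$ and on $p$ modulo $Nb^2m$.

\emph{Truncation.} Let $y=x^{\eta}$ with $\eta>0$ small. There are $O(x/b^2+1)$ primes $p\le x$ with $b^2\mid D$. So the terms with $b>y$ contribute $o(x/\log x)$. The zero-free half-plane gives the Lindel\"of bound for Dirichlet $L$-functions in that half-plane. Hence $\sum_{m>y}\chi_{D/b^2}(m)/m\ll y^{-c}$ for some $c>0$, and the terms with $m>y$ are negligible too.

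For $b,m\le y$ we apply the Chebotarev density theorem to $k(\zeta_{Nb^2m})/\QQ$. Under $\mathrm{RH}(\theta)$ the argument of \cite{LO} gives the error term $y^{O(1)}x^\theta\log x$, which is acceptable for small $\eta$. The group $\Gal(k\QQ^{\mathrm{ab}}/\QQ)$ is $H/H^g$. So the main term involves the mean $\EE F_{b,m}$ obtained by replacing $(c_p,p)$ with $(hG^g,\det h)$ for a Haar random $h\in H$.

We have $H=H_{(N)}\times\prod_{\ell\nmid N}\GL_2(\ZZ_\ell)$, where $H_{(N)}$ is the projection to the primes dividing $N$. It follows that
\[
\EE F_{b,m}\ll\frac1{\varphi(b^2)}\prod_{\substack{\ell\nmid Nb\\ v_\ell(m)\text{ odd}}}\frac1{\ell-1}.
\]
Thus $\sum\EE F_{b,m}/(bm)$ converges absolutely, and its sum is the mean value of $F(p,t)$ over the primes. It factors as $\EE F_N\cdot\prod_{\ell\nmid N}\EE F_\ell$. Here $F_N$ collects the terms in which $b$ and $m$ are composed of primes dividing $N$, and
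\begin{equation}\label{E:local}
F_\ell=\sum_{e}\ell^{-e}\Big(1-\frac{\chi_{D/\ell^{2e}}(\ell)}{\ell}\Big)^{-1},
\end{equation}
summed over the $e\geq0$ for which $D/\ell^{2e}$ is an $\ell$-adic discriminant.

\emph{The local factors.} Let $\ell$ be any prime. Consider the matrices in $\GL_2(\ZZ_\ell)$ with a given trace and determinant that are scalar modulo $\ell^e$ but not modulo $\ell^{e+1}$. They form a single conjugacy class, which is represented by multiplication on the order of discriminant $D/\ell^{2e}$.

Write such a matrix as a scalar plus $\ell^eZ$. The map $(\tr,\det)$ is smooth at $Z$, and $\ell(\ell^2-1)/(\ell-\chi_{D/\ell^{2e}}(\ell))$ non-scalar matrices modulo $\ell$ share the characteristic polynomial of $Z$. The change of variables multiplies volumes of matrices by $\ell^{-4e}$, and volumes of pairs $(\tr,\det)$ by $\ell^{-3e}$. So the $e$th term of \eqref{E:local} is the contribution of this class to the density of $(\tr,\det)$. Here $\GL_2(\ZZ_\ell)$ and $\ZZ_\ell\times\ZZ_\ell^\times$ carry their Haar probability measures.

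Therefore $\EE F_\ell$, as a function of $t$, is the density of the trace on $\GL_2(\ZZ_\ell)$. Next, $\nu(\cdot,c)$ is $[\SL_2(\ZZ/N\ZZ):G^g]$ times the average under conjugation of the characteristic function of $c$. The same computation thus shows that $\EE F_N$ is the density of the trace on $H_{(N)}$. These functions of $t$ are continuous, being uniform limits of locally constant functions. Their product is the limit in the definition of $C_t$.
\end{proof}

For fixed $t$, the assumption of Lemma~\ref{L:mass} fails for only $O(\sqrt x)$ primes $p\le x$. Partial summation then gives
\[
\sum_{p\le x}M(p,t)=\Big(\frac{C_t}3+o(1)\Big)\frac{x^{3/2}}{\log x}.
\]
Apply Theorem~\ref{T:main} with $B=1$ and $\varepsilon<1-\theta$. We obtain
\begin{equation}\label{E:Atrace}
\sum_{p\le x}A(p,t)=\Big(\frac{C_t}3+o(1)\Big)\frac{x^{3/2}}{\log x}.
\end{equation}

\subsection{Asymptotics for a fixed field}
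Fix $K\not\subseteq\QQ(\zeta_N)$, with discriminant $D_K$. The pairs $(p,t)$ with $\QQ(\sqrt D)=K$ correspond to conjugate pairs of elements $\alpha\in\OO_K$ of prime norm. Write $D=D_Kf_\alpha^2$. By Lemma~\ref{L:mass},
\[
M(p,t)=\frac{\sqrt p\,|\sin\arg\alpha|}{\pi}\,L(1,\chi_{D_K})\sum_{be\mid f_\alpha}\frac{\nu(\sigma_b,c_p)\mu(e)\chi_{D_K}(e)}{be}.
\]
For fixed $y$, the terms with $be\le y$ depend only on $\arg\alpha$, on $c_p$, and on $\alpha$ modulo a fixed integer. By the equidistribution theorems of Hecke and Chebotarev, their sum over $p\le x$ is $(c_y+o(1))x^{3/2}/\log x$ for some constant $c_y$.

If $m\mid f_\alpha$, then $p$ splits completely in the ring class field of conductor $m$. So the number of such $\alpha$ with $p\le x$ is $\ll x/(\varphi(m)\log x)$ for $m\le(\log x)^3$. For all $m$ it is $\ll x/m$, by counting lattice points. The terms with $be>y$ therefore contribute
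\[
\ll\Big(\sum_{m>y}\frac{\tau(m)}{m\varphi(m)}+o(1)\Big)\frac{x^{3/2}}{\log x},
\]
where $\tau$ is the divisor function. Hence $c_y$ has a limit as $y\to\infty$, which we call $C_K/3$. Theorem~\ref{T:main} now gives
\begin{equation}\label{E:Afield}
\sum_{p\le x}\ \sum_{\QQ(\sqrt{t^2-4p})=K}A(p,t)=\Big(\frac{C_K}3+o(1)\Big)\frac{x^{3/2}}{\log x}.
\end{equation}

\subsection{Proof of Theorems~\ref{T:trace} and~\ref{T:field}}
Take $U$ to be a suitable open subset of the $T$-line. Write $\Pi_u(x)$ and $C$ for the counting function and the constant in either theorem. Whether $p$ is counted by $\Pi_u(x)$ depends only on $u$ modulo $p$. Let $n_p$ be the number of residue classes for which it is counted.

Up to $O(1)$, the number $n_p$ is the term for $p$ in \eqref{E:Atrace} or \eqref{E:Afield}. So $S:=\sum_{p\le x}n_p\ll x^{3/2}/\log x$, and by partial summation
\[
\lambda:=\sum_{p\le x}\frac{n_p}p=(C+o(1))\frac{\sqrt x}{\log x}.
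\]
The mean of $\Pi_u(x)$ over $u\le X$ is $\lambda+O(S/X)$. This proves (i). By the Chinese remainder theorem,
\[
\frac1X\sum_{u\le X}(\Pi_u(x)-\lambda)^2\le\lambda+O(S^2/X).
\]
If $X/x^2\to\infty$, the right-hand side is $o(x/(\log x)^2)$. Chebyshev's inequality gives (ii). \qed

\appendix
\section{Point counts and small split primes}
\begin{lemma}\label{L:points}
Let $P\in\ZZ[j]$ have degree $e\ge1$, with leading coefficient and discriminant invertible in $\ZZ[1/Q]$, where $Q\geq2$. Let $Y$ be finite \'etale over $\Spec\ZZ[1/Q][j,1/P]$ of degree at most $m$, and suppose that $m!\mid Q$. Let $c(p)$ be the number of geometric components of $Y_\QQ$ fixed by Frobenius at $p$. Assuming $\mathrm{RH}(\theta)$, we have
\[
\sum_{p\le x,\ p\nmid Q}\big(|Y(\FF_p)|-c(p)p\big)\ll(me)^2(\log Q)\,x^{\theta+1/2}(\log x)^2
\]
with an absolute implied constant. The same bound holds unconditionally with $\theta=1$.
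\end{lemma}
\begin{proof}
The divisor $\{P=0\}\cup\{\infty\}$ is \'etale over $\ZZ[1/Q]$, and the cover is tame along it. By Abhyankar's lemma \cite[XIII]{SGA1}, $Y$ has a smooth compactification $\overline Y$ over $\ZZ[1/Q]$. So $J=\operatorname{Pic}^0(\overline Y_\QQ)$ is an abelian variety with good reduction away from $Q$. Its dimension is $g\le me$ by the Riemann--Hurwitz formula. For $p\nmid Q$, the trace formula gives
\[
|Y(\FF_p)|=c(p)p-a_p(J)+O(me).
\]
Weil's bound $|a_p(J)|\le2g\sqrt p$ settles the case $\theta=1$.

The exponent of each prime in the conductor $N_J$ is $O(g^2)$ \cite{LRS}, so $\log N_J\ll g^2\log Q$. Under $\mathrm{RH}(\theta)$, the explicit formula and partial summation give
\[
\sum_{p\le x}a_p(J)\ll x^{\theta+1/2}(\log x)^2(g+\log N_J).
\]
This is proved as in \cite[Theorem~5.15]{IK}, with each zero $\rho$ contributing $|x^\rho|\le x^{\theta+1/2}$. The primes dividing $Q$ account for $O(g\sqrt x\log Q)$ of this sum.
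\end{proof}

\begin{lemma}\label{L:split}
Fix $\varepsilon>0$. There is a constant $\kappa$ with the following property. Put $y=(\log x)^\kappa$, and let $\mathcal L$ be the set of primes $\ell\le y$ with $\ell\equiv1\pmod N$ and $\ell\nmid N_0N_1$. For large $x$ and each discriminant $-4x\le D<0$, at least $\log x$ primes $\ell\in\mathcal L$ have $\chi_D(\ell)=1$. This holds for all such $D$ under $\mathrm{RH}(\theta)$. Unconditionally it holds unless $\QQ(\sqrt D)$ is one of $O(x^{\varepsilon/2})$ fields.
\end{lemma}
\begin{proof}
Assume $\mathrm{RH}(\theta)$. Apply the explicit formula to the characters $\psi$ and $\psi\chi_D$, for $\psi$ modulo $N$. It gives
\[
\sum_{\ell\in\mathcal L}(1+\chi_D(\ell))\log\ell\ge\frac y{\varphi(N)}-O\big(y^\theta(\log x)^2\big).
\]
The primes dividing $D$ contribute $O(\log x)$. So any $\kappa>2/(1-\theta)$ works.

For the unconditional statement we use Linnik's argument. Take $\kappa>2$. If the conclusion fails for $D$, then the primitive character $\chi$ of $\QQ(\sqrt D)$ satisfies $|\sum_{\ell\in\mathcal L}\chi(\ell)|\ge|\mathcal L|/2$. Let $i$ be the least integer with $y^i\ge16x^2$. Apply the large sieve inequality \cite[Theorem~7.13]{IK} to the $i$th power of this sum. It shows that the number of such $\chi$ is
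\[
\ll y^i\,i!\,(4/|\mathcal L|)^i=x^{2/\kappa+o(1)}.
\]
So it suffices to take also $\kappa>4/\varepsilon$.
\end{proof}

\end{document}
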